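\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{On non-uniqueness of the maximal classical development \\ of a small perturbation of a gas at rest}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study classical solutions of the compressible Euler equations for a polytropic gas with exponent $1\le\gamma<3$ in $\R^d$ ($d=2,3$).
We prove that an arbitrarily small, smooth, compactly supported perturbation of the state of rest can have a continuum of maximal globally hyperbolic developments, any two of which take different values on an open set.
Smallness may be measured in $H^s$ for any $s<3d/2$, or by the supremum norm together with the $H^k$ norm of the gradient for any $k$.
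Non-uniqueness survives perturbations without symmetry.
The developments are sheets of one solution on a cone with a wing, a flat manifold which is immersed but not embedded in spacetime.
\end{abstract}

\section{Introduction} \label{SI}

We study the compressible Euler equations
\begin{equation} \label{EEu}
 \partial_t\rho+\operatorname{div}(\rho v)=0,\qquad
 \partial_tv+(v\cdot\nabla)v+\rho^{-1}\nabla P=0,\qquad P=\rho^\gamma/\gamma
\end{equation}
in $\R^d$, $d=2,3$, where $\rho>0$ is the density, $v$ is the velocity and $1\le\gamma<3$.
Put
\[
 \kappa=\frac{\gamma-1}{2}\in[0,1),\qquad h=\int_1^\rho y^{\kappa-1}\,dy,\qquad c=\rho^\kappa=1+\kappa h,
\]
so that $c$ is the speed of sound. For $U=(h,v)$ the equations become the symmetric hyperbolic system
\begin{equation} \label{ESy}
 \partial_th+v\cdot\nabla h+c\operatorname{div}v=0,\qquad
 \partial_tv+(v\cdot\nabla)v+c\nabla h=0,
\end{equation}
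and $U=0$ is the gas at rest with density one. We prescribe smooth data $U|_{t=0}=U_0$.

After a first singularity has appeared, a classical solution still makes sense at the points which sound from the singularity cannot reach. This is formalized as follows.
A Lipschitz curve $t\mapsto(t,x(t))$ is \emph{causal} if $|\dot x-v|\le c$ almost everywhere. These are the causal curves of the acoustical metric $-dt^2+c^{-2}|dx-v\,dt|^2$.
A (globally hyperbolic) \emph{development} of $U_0$ is a pair $(D,U)$ with three properties:
\begin{itemize}
\item $D$ is a relatively open subset of $[0,\infty)\times\R^d$ containing $\{t=0\}$;
\item $U$ is a smooth solution of \eqref{ESy} in $D$ with $c>0$ and $U|_{t=0}=U_0$;
\item every causal curve in $D$ defined on an interval $(t_1,t_2]$ converges in $D$ as $t\downarrow t_1$.
\end{itemize}
The last property says that $\{t=0\}$ is a Cauchy hypersurface.
A development is \emph{maximal} if no development properly extends it.

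The question we address is whether the maximal development is unique when the data are small. The answer is negative.

\begin{thm} \label{TMain}
Let $d\in\{2,3\}$, $1\le\gamma<3$, $\varepsilon>0$, $s<3d/2$ and $k\in\mathbb{N}$. Choose either of the conditions
\[
 \text{\rm(a)}\quad \|U_0\|_{H^s(\R^d)}<\varepsilon,\qquad\qquad
 \text{\rm(b)}\quad \|U_0\|_{L^\infty(\R^d)}+\|\nabla U_0\|_{H^k(\R^d)}<\varepsilon .
\]
Then there are radially symmetric data $U_0\in C_c^\infty(\R^d)$ satisfying that condition and having the following properties.
\begin{enumerate}
\item[(i)] $U_0$ has a continuum of maximal developments, any two of which take different values on a nonempty open set where both are defined.
\item[(ii)] Every $V_0\in C_c^\infty(\R^d)$ sufficiently close to $U_0$ in $H^3(\R^d)$ has two maximal developments which differ on such a set. No symmetry is required of $V_0$, and it may have vorticity.
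\end{enumerate}
If $d=3$ and $2<p\le\infty$, one may require in addition that $\|U_0\|_{W^{k,p}}<\varepsilon$.
\end{thm}

Since $3d/2>d/2+1$, condition (a) covers spaces in which \eqref{ESy} is classically well-posed, for instance $H^4(\R^3)$ and $H^{5/2}(\R^2)$.
The supports of our data grow as $\varepsilon\to0$, so the theorem says nothing about small data with a fixed support.
We also leave open the cases $\gamma\ge3$ and, in (a), $s\ge3d/2$.

Physically, our data are a very weak spherical sound wave which converges from far away. It gains strength and sharpens into a thin front, behind which the gas moves inward at supersonic speed. The gas behind the front and the undisturbed gas ahead of it then both determine a classical solution at the same points of spacetime.

The idea of the proof comes from the work of Y.~Giga and Z.~Gu \cite{GG} on a collapsing bubble.
They glue a wing to a domain, keep apart the portions of the wing which overlap in $\R^d$, and solve a free boundary problem on the resulting flat manifold past the time of self-intersection. Continuing a solution past a self-intersection goes back to \cite{GI}; see also \cite{CS}.
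We make such a gluing in spacetime. To a sound cone in which the gas is at rest we attach a wing carrying a strong wave, and we solve the equations on the wing regardless of whether it runs over the cone. It does so, and each way of cutting the overlap gives a development.

For large data an overlap is easy to arrange. If $U_0=(0,\pm3e_1)$ on the unit balls centered at $\mp2e_1$, the domains of dependence of the two balls meet at $(t,x)=(2/3,0)$.
The difficulty lies in starting from small data, because the solution has to grow to supersonic size without losing smoothness anywhere in the past of the overlap.
We reverse time and prove that a strong wave adjacent to the state of rest exists forever and decays, together with all its derivatives.
The proof rests on two gradient variables which satisfy a cooperative system on both sides of the sonic speed.

We now describe earlier work. For the Einstein equations the maximal development is unique by the theorem of Y.~Choquet-Bruhat and R.~Geroch \cite{CBG}.
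F.~C.~Eperon, H.~S.~Reall and J.~J.~Sbierski \cite{ERS} discovered that uniqueness can fail for a quasilinear wave equation on a fixed background. Their example concerns the Born--Infeld equation in one space dimension, and the observation that non-uniqueness results from a solution overlapping its own domain is theirs.
They also proved uniqueness when a maximal development lies on one side of its boundary, and when one vector field is timelike for all solutions. For subsonic flows $\partial_t$ is such a field, which suggests that small data should be safe.
An example of non-uniqueness for Burgers' equation is given in \cite{AS22}, \cite{AS26}.

For the Euler equations, breakdown of small solutions was proved by T.~C.~Sideris \cite{Si}. The maximal development of small irrotational data was studied by D.~Christodoulou \cite{Ch} and by Christodoulou and S.~Miao \cite{CM}; see also the recent paper \cite{KWYY}.
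Portions of its boundary were constructed without symmetry by L.~Abbrescia and J.~Speck \cite{AS22}, \cite{AS26} and by S.~Shkoller and V.~Vicol \cite{SV}. In \cite{AS26} its uniqueness is described as a fundamental open problem.
Uniqueness was proved for a solution of a model equation in \cite{ABSS}, whose Appendix~B asks whether other data for that model have several maximal developments.
Most recently Abbrescia, Speck and D.~Yu \cite{ASY} proved existence and uniqueness for a class of small spherically symmetric data for the three-dimensional Euler equations.
Theorem~\ref{TMain} shows that such a result cannot follow from smallness in the sense of (a) or (b) alone.

Some of our tools have precedents. Invariant regions for gradient variables were used for supersonic radial flows in \cite{CEHS}, and a backward Goursat problem was used in \cite{CCZ}. Spherical rarefaction waves with a given exterior flow were constructed in \cite{Zh}. Our function $\mu$ plays the role of the inverse foliation density of \cite{Ch}.

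Section~\ref{SD} explains how developments are extracted from a solution on a spacetime with a wing.
Section~\ref{SC} rewrites the radial equations in characteristic coordinates.
In Section~\ref{SG} we state a global solvability theorem and deduce from it a quantitative form of Theorem~\ref{TMain}.
The solvability theorem is proved in Section~\ref{SP}.

\section{Spacetime with a wing} \label{SD}

We first allow a solution to live on a manifold lying over spacetime.

\begin{definition} \label{DIm}
An \emph{immersed solution} consists of a Hausdorff manifold $M$ with boundary, a local diffeomorphism $\pi:M\to[0,\infty)\times\R^d$, and a smooth function $U$ on $M$ with $c>0$ which solves \eqref{ESy} in the coordinates $(t,x)=\pi$.
An open set $O\subset M$ is \emph{past-complete} if every causal curve in $O$ defined on an interval $(t_1,t_2]$ converges in $O$ as $t\downarrow t_1$.
A \emph{sheet} is a past-complete open set on which $\pi$ is injective.
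\end{definition}

We give $M$ the flat metric pulled back by $\pi$. The next construction is the spacetime version of the domain with $\delta$-wing of \cite{GG}.

\begin{definition} \label{DW}
Let solutions be given on two relatively open sets $K,W\subset[0,\infty)\times\R^d$, and suppose that they agree on a set $G$ which is both open and closed in $K\cap W$.
In the disjoint union of $K$ and $W$, identify the two copies of each point of $G$, and no other points.
We call the quotient $M$ the spacetime $K$ \emph{with wing} $W$.
\end{definition}

The quotient is Hausdorff because $G$ is closed in $K\cap W$, so it carries an immersed solution. Two points of $M$ lie over each point of $(K\cap W)\setminus G$.

\begin{lem} \label{LUn}
A union of past-complete open sets is past-complete. Every development extends to a maximal development.
\end{lem}

\begin{proof}
Let $\Gamma$ be a causal curve in the union, defined on $(t_1,t_2]$, and let $O$ be one of the sets containing $\Gamma(t_2)$.
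Let $t'$ be the infimum of all $t\ge t_1$ with $\Gamma((t,t_2])\subset O$. Then $\Gamma$ converges in $O$ as $t\downarrow t'$.
If $t'>t_1$, the limit is $\Gamma(t')$, which contradicts the openness of $O$. So $\Gamma$ stays in $O$ and converges there.
In particular the union of a chain of developments is a development, and Zorn's lemma gives the second assertion.
\end{proof}

Write \eqref{ESy} as $\partial_tU+\sum_jA^j(U)\partial_jU=0$. The matrices $A^j(U)$ are symmetric and affine in $U$. For a unit vector $n$, the smallest eigenvalue of $\sum_jn_jA^j(U)$ is $v\cdot n-c$.

We use the following theorem of T.~Kato \cite{Ka}. Let the right-hand side be a given $F\in C_c^\infty([0,\infty)\times\R^d)$. Then the Cauchy problem is locally well-posed in $H^3(\R^d)$, and data in $C_c^\infty$ give smooth solutions. Moreover, for each $t_1>0$ the set of data whose solution exists in $C([0,t_1];H^3)$ is open in $H^3$, and on this set the solution depends continuously on the data.

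\begin{lem} \label{LSl}
Let $M'$ be a sheet. Suppose that for small $t$ the set $\pi(M')$ is $\{|x|<\varrho(t)\}$, that $U$ is smooth up to its lateral boundary, and that $\varrho'=v\cdot x/|x|-c$ on this boundary.
Let $U_0\in C_c^\infty(\R^d)$ have $c>0$ and agree with $U|_{t=0}$ for $|x|<\varrho(0)$.
Then for small $t_0>0$ the solution $U$ extends to a development of $U_0$ on
\[
 D=\pi(M')\cup\big([0,t_0)\times\R^d\big).
\]
\end{lem}

\begin{proof}
Let $\tilde U$ be the local solution with data $U_0$ on $[0,t_0]\times\R^d$. We have
\[
 \Big|\Big(\partial_t+\sum_jA^j(U)\partial_j\Big)(\tilde U-U)\Big|\le C|\tilde U-U| .
\]
In the derivative of $\int_{|x|<\varrho(t)}|\tilde U-U|^2dx$ the boundary term is non-positive, since $\varrho'$ is the smallest eigenvalue in the direction $x/|x|$.
Gronwall's inequality gives $\tilde U=U$ where both are defined.
The slab is past-complete because $\tilde U$ is bounded, so $D$ is past-complete by Lemma~\ref{LUn}.
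\end{proof}

By finite speed of propagation, the solution in the slab has bounded support.

\begin{lem} \label{LSt}
Let $(D,U)$ be a development obtained from Lemma~\ref{LSl}, and let $z\in D$. Suppose that a compact set $J\subset D$ contains all causal curves in $D$ with future endpoint $z$.
Then for each $\varepsilon'>0$, every $V_0\in C_c^\infty$ sufficiently close to $U_0$ in $H^3$ has a development $(D',V)$ with $z\in D'$ and $|V(z)-U(z)|<\varepsilon'$.
\end{lem}

\begin{proof}
Multiply $U$ by a cut-off function with values in $[0,1]$, supported in $D$ and equal to one near $J$ and for $t\le t_0/2$. We may do so in such a way that the product $\bar U$ is smooth and compactly supported. Its sound speed has a positive lower bound.
It solves $\partial_t\bar U+\sum_jA^j(\bar U)\partial_j\bar U=F$, where $F\in C_c^\infty$ vanishes near $J$ and for $t<t_0/2$.

Fix $t_1$ larger than $t_0$ and the time of $z$. By Kato's theorem, the equation with this right-hand side and data $V_0$ has a smooth solution $V$ on $[0,t_1]\times\R^d$, and $V\to\bar U$ uniformly as $V_0\to U_0$ in $H^3$.
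Let $D'$ consist of the points $z'$ with $t<t_1$ such that no $V$-causal curve with future endpoint $z'$ meets $\operatorname{spt}F$.
Then $D'$ contains $\{t<t_0/2\}$, it contains the causal past of each of its points, and $V$ solves \eqref{ESy} there.

Causal curves are uniformly Lipschitz, and the condition $|\dot x-v|\le c$ is convex in $\dot x$. Hence it passes to uniform limits of the curves and of the coefficients.
By the Arzel\`a--Ascoli theorem $D'$ is open, so $(D',V)$ is a development.
If $z\notin D'$ along a sequence $V_0\to U_0$, the same compactness gives a $\bar U$-causal curve from $\operatorname{spt}F$ to $z$.
This is impossible: as $\bar U=U$ near $J$, such a curve cannot leave $J$ when it is followed backward from $z$.
\end{proof}

\section{Characteristic transform} \label{SC}

The system \eqref{ESy} is invariant under the reversal $(h,v)(t,x)\mapsto(h,-v)(T-t,x)$.
We construct an expanding wave and reverse it afterwards. Its time variable is denoted by $\tau$.

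\subsection{Transformed equations} \label{SST}

Let $r=|x|$, let $h=h(\tau,r)$, and let the velocity be $u(\tau,r)x/r$. Put
\[
 N=d-1,\qquad q=u/r,\qquad S=Ncq,\qquad a=h+u,\qquad b=h-u .
\]
Then \eqref{ESy} is equivalent to
\[
 \big(\partial_\tau+(u+c)\partial_r\big)a=-S,\qquad \big(\partial_\tau+(u-c)\partial_r\big)b=-S .
\]
We regard $Z=(\tau,r,a,b)$ as a function of two characteristic coordinates $(\alpha,\beta)$. With
\[
 \mu=-\tau_\alpha,\qquad \nu=\tau_\beta,
\]
the equations read
\begin{align}
 r_\beta&=(u+c)\nu, & a_\beta&=-S\nu, \label{EBe}\\
 r_\alpha&=(c-u)\mu, & b_\alpha&=S\mu. \label{EAl}
\end{align}
Equality of the two expressions for $r_{\alpha\beta}$ gives
\begin{equation} \label{ETa}
 -2c\,\tau_{\alpha\beta}=(u+c)_\alpha\nu+(u-c)_\beta\mu .
\end{equation}
Combining \eqref{ETa} with the $\alpha$-derivative of \eqref{EBe} and the $\beta$-derivative of the second equation in \eqref{EAl}, we get a system
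\begin{equation} \label{EDa}
 Z_{\alpha\beta}=H(Z,Z_\alpha,Z_\beta),
\end{equation}
where $H$ is smooth as long as $r>0$ and $c>0$.

Conversely, let $Z$ solve \eqref{EDa} in a rectangle. Then the differences of the two sides in \eqref{EBe} are independent of $\alpha$, and those in \eqref{EAl} are independent of $\beta$. So \eqref{EBe} and \eqref{EAl} hold everywhere if they hold on the left and the lower side respectively.

The Goursat problem for \eqref{EDa}, with smooth data on these two sides, is uniquely solvable on a small square by Picard iteration \cite[Chapter~V]{CH}, and the solution is smooth.
The size of the square depends only on bounds for $Z$, $1/r$, $1/c$ and the first derivatives of the data.
Hence a priori bounds for $Z$, $1/r$, $1/c$, $Z_\alpha$, $Z_\beta$ allow us to fill any rectangle square by square.

\subsection{Equations for the derivatives} \label{SSD}

The two gradient variables mentioned in the introduction are
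\[
 X=u_\alpha-c\mu q,\qquad Y=c\nu q-u_\beta .
\]
We also put
\[
 E_\pm=Nc\pm(1+\kappa d)u,\qquad G_\pm=(d+1)c\pm(1-\kappa d)u .
\]

\begin{lem} \label{LId}
A smooth solution of \eqref{EBe}, \eqref{EAl} satisfies
\begin{gather}
 u_\alpha=X+c\mu q,\qquad h_\alpha=X+dc\mu q, \label{EUh}\\
 \mu_\beta=-\nu_\alpha=\frac{1+\kappa}{2c}(\nu X-\mu Y)+(1+\kappa d)q\mu\nu, \label{EMu}\\
 2rX_\beta=-E_+\nu X+G_+\mu Y,\qquad 2rY_\alpha=G_-\nu X-E_-\mu Y. \label{EXY}
\end{gather}
\end{lem}

\begin{proof}
From $h=u+b=a-u$ we get \eqref{EUh} and $h_\beta=Y-dc\nu q$. Since $c=1+\kappa h$, substitution in \eqref{ETa} gives \eqref{EMu}.
Next,
\[
 q_\alpha=X/r+\mu q^2,\qquad q_\beta=-Y/r-\nu q^2 .
\]
As $\nu_\alpha+\mu_\beta=0$, we have $2u_{\alpha\beta}=a_{\alpha\beta}-b_{\alpha\beta}=-S_\alpha\nu-S_\beta\mu$. These formulas and \eqref{EMu} yield
\begin{align*}
 2ru_{\alpha\beta}&=-N(c+\kappa u)\nu X+N(c-\kappa u)\mu Y,\\
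 2r(c\mu q)_\beta&=(1+\kappa)u\,\nu X-\big(2c+(1-\kappa)u\big)\mu Y,\\
 2r(c\nu q)_\alpha&=\big(2c-(1-\kappa)u\big)\nu X+(1+\kappa)u\,\mu Y ;
\end{align*}
in each line the terms containing $\mu\nu q^2$ cancel.
Now use $X_\beta=u_{\alpha\beta}-(c\mu q)_\beta$ and $Y_\alpha=(c\nu q)_\alpha-u_{\alpha\beta}$.
\end{proof}

\subsection{Invertibility of the transform} \label{SSI}

\begin{lem} \label{LInv}
Let $Z$ be a smooth solution on $I\times[0,\infty)$, where $I$ is an interval. Suppose that $r,c,\mu>0$, $\inf\nu>0$ and $\tau(\alpha,0)=-\alpha$.
Then $(\alpha,\beta)\mapsto(\tau,r)$ is a diffeomorphism onto its image, where $(h,u)$ solves the radial Euler equations. Moreover,
\begin{equation} \label{EDr}
 \partial_r=\frac1{2c}\Big(\frac1\mu\partial_\alpha+\frac1\nu\partial_\beta\Big),\qquad
 dr=2c\mu\,d\alpha\quad\text{on each level set of }\tau .
\end{equation}
Along a curve satisfying $|dx/d\tau-ux/r|\le c$, the function $\alpha$ is non-increasing and $\beta$ is non-decreasing in $\tau$.
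\end{lem}

\begin{proof}
By \eqref{EBe} and \eqref{EAl},
\[
 dr-(u+c)\,d\tau=2c\mu\,d\alpha,\qquad dr-(u-c)\,d\tau=2c\nu\,d\beta .
\]
This shows that the map is a local diffeomorphism, and it gives \eqref{EDr} and the last assertion.
For fixed $\alpha$, the function $\tau$ increases from $-\alpha$ to $\infty$. So the level set $\{\tau=\tau_0\}$ is a graph over the interval $I\cap[-\tau_0,\infty)$. Since $r$ increases strictly along this graph, the map is injective.
\end{proof}

\section{Global solvability and the existence of overlapping sheets} \label{SG}

\subsection{Global solvability} \label{SSG}

Let
\[
 f(\alpha)=f_\infty e^{-1/\alpha}\quad(\alpha>0),\qquad f(\alpha)=0\quad(\alpha\le0),\qquad f_\infty=\frac5{1-\kappa}.
\]
For constants $L,R\ge3$ to be chosen, we solve \eqref{EBe}, \eqref{EAl} on $Q=[-1,2L]\times[0,\infty)$ with the data
\begin{equation} \label{EGo}
\begin{aligned}
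 &\tau=\beta+1,\quad r=R+\beta-1,\quad a=b=0 &&\text{on }\alpha=-1,\\
 &\tau=-\alpha,\quad a=f(\alpha),\quad r_\alpha=c-u,\quad b_\alpha=S &&\text{on }\beta=0 .
\end{aligned}
\end{equation}
The second line determines $r$ and $b$ on $\beta=0$ through ordinary differential equations.
For $\alpha\le0$ the solution is the state of rest:
\begin{equation} \label{ERe}
 \tau=\beta-\alpha,\qquad r=R+\beta+\alpha,\qquad h=u=0 .
\end{equation}
The function
\[
 \xi=r-\tau-R
\]
measures the position relative to the sound cone $r=R+\tau$, which contains the line $\alpha=0$.

\begin{lem} \label{LDa}
One can choose $L$ and $R$ so that the data on $\beta=0$ exist for $\alpha\le2L$ and satisfy
\[
 r\ge R/2,\qquad f'/4\le X\le f'/2,\qquad \xi(L,0)<-1 .
\]
\end{lem}

\begin{proof}
Choose $L\ge3$ with $2L-\frac52\int_0^Le^{-1/\alpha}d\alpha\le-2$. This is possible because the integrand tends to one.
As long as $r\ge R/2$, the equation $b_\alpha=Nc(f-b)/(2r)$ and $f'\ge0$ give $0\le b\le f$. So $0\le u\le f/2$, and $c$ lies between $1$ and $1+\kappa f_\infty$.
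Thus $r-R=O(1)$ and $b=O(1/R)$ as $R\to\infty$ with $L$ fixed, and the data exist for large $R$.
For $\alpha>0$,
\[
 \xi_\alpha=1+c-u=2-\tfrac52e^{-1/\alpha}+\tfrac{1+\kappa}2b,\qquad X=\tfrac12f'-\big(1+\tfrac N2\big)\frac{cu}r .
\]
Since $\xi(0,0)=0$ and $f=\alpha^2f'\le4L^2f'$, the claims follow for large $R$.
\end{proof}

We fix these $L$ and $R$. From now on the constants in $\lesssim$ and $\approx$ may depend on $d,\gamma,L,R$, on the order of differentiation, and on $\eta$ and $\chi$ below, but never on $\alpha$, $\beta$ or $T$. Put
\[
 \sigma=R+\beta,\qquad w=w(\sigma)=\begin{cases}2\sqrt\sigma,& d=2,\\ \log\sigma,& d=3,\end{cases}
\]
so that $dw/d\sigma=\sigma^{-N/2}$. The function $w$ will be the width of the wave.

\begin{thm} \label{TGl}
The problem \eqref{EBe}, \eqref{EAl}, \eqref{EGo} has a smooth solution on all of $Q$. For $\alpha\ge0$ it has the following properties.
\begin{enumerate}
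\item[(i)] $0\le u\le h\le f_\infty$, and $u>0$ if $\alpha>0$.
\item[(ii)] $r\approx\sigma$, $\nu\approx1$ and $\mu\approx1+f'(\alpha)w$.
\item[(iii)] For every smooth function $\chi(\alpha)$, every integer $j\ge0$ and every $\eta>0$,
\[
 \big|\partial_r^j(\chi h,\chi u)\big|\lesssim\sigma^{-N/2}w^{\eta-1}\mu^{1-j}.
\]
\end{enumerate}
\end{thm}

The proof is given in Section~\ref{SP}. By (i) and (ii), Lemma~\ref{LInv} applies to this solution.

\subsection{Construction of a cone with a wing} \label{SSW}

Fix $T>0$ and let $t=T-\tau$. Define
\[
 K=\{\tau\le T,\ |x|<R+\tau\},\qquad
 W=\{\tau\le T,\ -1<\alpha<L,\ \beta>0\},
\]
where $\alpha$ and $\beta$ are regarded as functions of $(\tau,|x|)$ by Lemma~\ref{LInv}.
On $K$ we take $U=0$, and on $W$ we take the reversed wave $U=(h,-ux/|x|)$.
By \eqref{ERe} they agree on $G=W\cap\{\alpha<0\}\subset K$. This set is closed in $K\cap W$, because the points with $\alpha=0$ are not in $K$.
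Let $M$ be the cone $K$ with wing $W$.

For $\tau>0$, formula \eqref{EDr} shows that $\xi\ge0$ in $W\setminus G$.
So $\pi$ maps $M\cap\{\tau>0\}$ bijectively onto a set $\{|x|<\varrho(t)\}$. Its lateral boundary is $\alpha=L$, and there $\varrho'=-u-c$, as Lemma~\ref{LSl} requires.

For $0<\delta<1$ let $M_\delta\subset M$ be the union of the three open sets
\[
 M\cap\{\tau>0\},\qquad K\cap\{\xi<-\delta\},\qquad
 W\cap\Big\{\alpha>0,\ \min_{0\le\alpha'\le\alpha}\xi(\alpha',\beta)>-\delta\Big\}.
\]

\begin{prop} \label{PSh}
Each $M_\delta$ is a sheet. For each $z\in M_\delta$, all causal curves in $M$ with future endpoint $z$ lie in a compact set $J(z)\subset M_\delta$.
\end{prop}

\begin{proof}
We know that $\pi$ is injective where $\tau>0$. Where $\tau\le0$, the points of $M_\delta$ coming from $K$ have $\xi<-\delta$, and those coming from $W$ have $\xi>-\delta$. So $\pi$ is injective on $M_\delta$.

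If $z\in K$, let $J(z)$ be the closed backward cone of speed one with vertex $z$. It lies in $K$. On it $\tau\ge\tau(z)$ and $\xi\le\xi(z)$, so it lies in $M_\delta$.

Otherwise $z\in W$ has coordinates $\alpha_0\ge0$ and $\beta_0>0$. Let $J(z)$ be the compact set
\[
 \big(W\cap\{0\le\alpha\le\alpha_0,\ \beta\ge\beta_0\}\big)\cup\big(M\cap\{\tau\ge\beta_0,\ \xi\le0\}\big).
\]
By Lemma~\ref{LInv}, a causal curve followed backward from $z$ stays in the first set unless it reaches $\alpha=0$. At such a point $\tau=\beta\ge\beta_0$, and from then on the curve stays in the second set.

It remains to see that $J(z)\subset M_\delta$. The second set, and the part $\alpha=0$ of the first, lie in $\{\tau>0\}$.
On the first set $\tau\ge\tau(z)$, which settles the case $\tau(z)>0$. If $\tau(z)\le0$, then $z$ belongs to the third set in the definition of $M_\delta$. So do all points of the first set with $\alpha>0$, because $\xi_\beta=(u+c-1)\nu\ge0$.

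Finally, a causal curve has finite length in the flat metric, and it stays in the compact set $J(z)$ determined by its future endpoint. Hence it converges in $M_\delta$.
\end{proof}

\subsection{Construction of initial data} \label{SSV}

Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ for $\alpha\le L$ and $\chi=0$ for $\alpha\ge3L/2$.
On the slice $\tau=T$, that is $t=0$, define
\[
 U_T(x)=\chi(\alpha)\big(h,-ux/|x|\big)\quad\text{for }0\le\alpha\le2L,\qquad U_T(x)=0\quad\text{elsewhere}.
\]
By \eqref{ERe}, $U_T\in C_c^\infty(\R^d)$. It is radial, it has $c\ge1$, and it agrees with the solution on $M\cap\{t=0\}$.

\begin{prop} \label{PSm}
Let $T$ be large and write $w=w(T)$. For every $\eta>0$ and $j\ge0$,
\[
 \|\nabla^jU_T\|_{L^\infty}\lesssim T^{-N/2}w^\eta,\qquad
 \|\nabla^jU_T\|_{L^2}\lesssim
 \begin{cases} w^{1/2+\eta},& j=0,\\ w^{-1/2+\eta},& j=1,\\ w^{-1+\eta},& j\ge2.\end{cases}
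\]
The support of $U_T$ has measure $\lesssim T^Nw$.
\end{prop}

\begin{proof}
On the slice, $\beta-T=\int_0^\alpha\mu(\alpha',\beta)\,d\alpha'$ lies between $0$ and $Cw(\sigma)$. Hence $r\approx\sigma\approx T$ and $1\lesssim\mu\lesssim w\lesssim r$.
A Cartesian derivative of order $j$ is bounded by $C\sum_{i\le j}r^{i-j}|\partial_r^i(\chi h,\chi u)|$. Since $1/r\lesssim1/\mu$, Theorem~\ref{TGl} gives
\[
 |\nabla^jU_T|\lesssim T^{-N/2}w^{\eta-1}\mu^{1-j}.
\]
By \eqref{EDr}, $r^Ndr\approx T^N\mu\,d\alpha$. Therefore
\[
 \|\nabla^jU_T\|_{L^2}^2\lesssim w^{2\eta-2}\int_0^{2L}\mu^{3-2j}\,d\alpha ,
\]
and all assertions follow from $1\lesssim\mu\lesssim w$.
\end{proof}

\subsection{Overlapping sheets} \label{SSO}

The following statement, together with Proposition~\ref{PSm}, is the quantitative version of the main result.

\begin{thm} \label{TOv}
For every $T>0$, the data $U_T$ have developments $(D_\delta,U_\delta)$, $0<\delta<1$, with the following property. If $\delta<\delta'$, there is a point $z\in D_\delta\cap D_{\delta'}$ with $U_\delta(z)=0\ne U_{\delta'}(z)$.
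Moreover, $U_T$ has properties {\rm(i)} and {\rm(ii)} of Theorem~\ref{TMain}.
\end{thm}

\begin{proof}
Apply Lemma~\ref{LSl} to the sheet $M_\delta$ to obtain $(D_\delta,U_\delta)$.
Let $\delta<\delta'$. By Lemma~\ref{LDa} there is $\beta\in(0,T)$ with $\xi(L,\beta)<-1$. Since $\xi(0,\beta)=0$, there is a smallest $\alpha\in(0,L)$ with
\[
 \xi(\alpha,\beta)=-\frac{\delta+\delta'}2 .
\]
Let $z$ be a point of spacetime with these coordinates.
As a point of $W$ it belongs to $M_{\delta'}$, and the velocity there is nonzero by Theorem~\ref{TGl}(i).
Since $\xi<-\delta$, it is also a point of $K$. As such it belongs to $M_\delta$, and there $U=0$.

By continuity the two solutions differ near $z$. Extending each $(D_\delta,U_\delta)$ to a maximal development by Lemma~\ref{LUn}, we obtain (i).

For (ii), fix $\delta<\delta'$ and $z$ as above. By the proof of Lemma~\ref{LUn}, causal curves in $D_\delta$ ending at $z$ stay in $\pi(M_\delta)$, and likewise for $\delta'$.
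So Proposition~\ref{PSh} allows us to apply Lemma~\ref{LSt} to both developments, with $\varepsilon'=|U_{\delta'}(z)|/2$.
This gives two developments of $V_0$ which differ at $z$, and we extend them to maximal ones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TMain}]
The equations and the notion of development are invariant under $(t,x)\mapsto(\lambda t,\lambda x)$. So $U_0=U_T(\cdot/\lambda)$ has properties (i) and (ii) for all $T,\lambda>0$.

For (b), take $\lambda=1$ and let $T\to\infty$ in Proposition~\ref{PSm}.

For (a) we may assume $2\le s<3d/2$. Interpolation between integer orders gives $\|U_T\|_{\dot H^s}\lesssim w^{-1+\eta}$. With $\lambda=w^{-3/(2s)}$ we obtain
\[
 \|U_0\|_{H^s}\lesssim\lambda^{d/2}w^{1/2+\eta}+\lambda^{d/2-s}w^{-1+\eta}=2w^{\frac12-\frac{3d}{4s}+\eta}.
\]
The exponent is negative for small $\eta$, so the norm tends to zero as $T\to\infty$.

If $d=3$, then $w=\log T$. For either choice of $\lambda$, Proposition~\ref{PSm} gives $\|U_0\|_{W^{k,p}}\lesssim T^{-1+2/p}(\log T)^C$, which tends to zero when $p>2$.
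\end{proof}

\section{Proof of the global solvability} \label{SP}

We prove Theorem~\ref{TGl} in four steps: signs, a priori bounds, decay, and higher derivatives.
In view of \eqref{ERe}, only $\alpha\ge0$ needs attention. We have
\[
 r=\sigma,\quad u=h=Y=0,\quad \nu=1\quad\text{on }\alpha=0,\qquad\qquad \mu=1\quad\text{on }\beta=0 .
\]
We shall also use
\begin{equation} \label{Ef}
 f(\alpha)+\sup_{\alpha'\le\alpha}f'(\alpha')\lesssim f'(\alpha)\qquad(0\le\alpha\le2L).
\end{equation}
This holds because $f=\alpha^2f'$, and $f'$ is increasing near $0$ and positive on $(0,2L]$.

\subsection{Signs} \label{SSS}

In this and the next subsection, $Z$ is a smooth solution with $r,c>0$ on a rectangle $Q'=[0,\alpha_1]\times[0,\beta_1]\subset Q$.

\begin{lem} \label{LSi}
On $Q'$ we have $\mu,\nu,G_\pm>0$ and $X,Y\ge0$. Moreover $u_\alpha\ge0$ and $0\le b\le a\le f(\alpha)$.
\end{lem}

\begin{proof}
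Suppose that $\mu,\nu,G_\pm\ge0$ on $\lambda Q'$ for some $\lambda\in[0,1]$.
After we use integrating factors, \eqref{EXY} becomes a linear Volterra system for $(X,Y)$ with non-negative kernels. Its data $X(\alpha,0)$ and $Y(0,\beta)$ are non-negative. The Picard iterates are therefore non-negative, and $X,Y\ge0$ on $\lambda Q'$.

Now \eqref{EMu} gives $\mu_\beta\ge-C\mu$ and $\nu_\alpha\ge-C\nu$, where $C$ may depend on the solution. So $\mu,\nu>0$.
From $u_\alpha=X+(c\mu/r)u$ we get $u\ge0$ and $u_\alpha\ge0$. Then $b_\alpha\ge0$ and $a_\beta\le0$, whence $0\le b\le a\le f$.

In particular $0\le u\le f_\infty/2$ and $c=1+\kappa(u+b)\ge1+\kappa u$. It follows that
\[
 \frac uc\le\frac{f_\infty}{2+\kappa f_\infty}=\frac5{2+3\kappa}\le\frac52,\qquad \frac{\kappa u}c<1 .
\]
Hence $|1-\kappa d|\,u\le\max(5/2,d)\,c<(d+1)c$, that is, $G_\pm>0$.

So the weak inequalities $\mu,\nu,G_\pm\ge0$ on $\lambda Q'$ imply the strict ones. They hold for $\lambda=0$, and by continuity they hold for $\lambda=1$.
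\end{proof}

In particular $0\le u\le h\le f_\infty$, and $c$ is bounded with $c\ge1$.

\subsection{A priori bounds} \label{SSA}

\begin{lem} \label{LAp}
On $Q'$, with constants independent of $Q'$,
\[
 r\approx\sigma,\qquad \int_0^\alpha\mu\,d\alpha'\lesssim\sigma,\qquad \nu\approx1,\qquad |\nu-1|+\sigma Y\lesssim u .
\]
\end{lem}

\begin{proof}
Since $\mu,\nu>0$, we have $-\alpha\le\tau\le\beta$. So \eqref{EBe} gives $r\lesssim\sigma$.
By \eqref{EAl}, $\int_0^\alpha\mu q\,d\alpha'\le b\le f_\infty$ and
\[
 \log\frac r\sigma=\int_0^\alpha\frac{c\mu}r\,d\alpha'-\int_0^\alpha\mu q\,d\alpha' .
\]
This identity shows both that $r\gtrsim\sigma$ and that $\int_0^\alpha\mu/r\,d\alpha'\lesssim1$. Also $\int_0^\alpha X\,d\alpha'\le u$ by \eqref{EUh}.

From \eqref{EMu} and \eqref{EXY},
\[
 |\nu_\alpha|\lesssim(X+\mu q)\nu+\frac\mu\sigma\,\sigma Y,\qquad
 |(\sigma Y)_\alpha|\lesssim X\nu+\frac\mu\sigma\,\sigma Y .
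\]
The coefficients have bounded integrals in $\alpha$, so $\nu+\sigma Y\lesssim1$ by Gronwall's inequality.
The second inequality then gives $\sigma Y\lesssim\int_0^\alpha X\,d\alpha'\le u$.
As $u$ is non-decreasing in $\alpha$, the first one gives $|\nu-1|\lesssim u$.
Finally $\nu_\alpha\ge-C(X+\mu q)\nu$, and so $\nu\gtrsim1$.
\end{proof}

By this lemma, \eqref{EMu} and \eqref{EXY} form a linear system of ordinary differential equations in $\beta$ for $(\mu,X)$ with bounded coefficients. So $\mu+X\lesssim e^{C\beta}$.
The derivatives $Z_\alpha$ and $Z_\beta$ are controlled by $\mu,\nu,X,Y$. Thus we have all the bounds required in Subsection~\ref{SST}, and the solution exists and is smooth on $Q$.

\subsection{Decay} \label{SSDe}

\begin{lem} \label{LDe}
For $0\le\alpha\le2L$ and $\beta\ge0$,
\[
 a\lesssim f\sigma^{-N/2},\qquad X\approx f'\sigma^{-N/2},\qquad \mu\approx1+f'w .
\]
\end{lem}

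\begin{proof}
Since $a_\beta=-Ncq\nu$ and $0\le a\le f_\infty$, for every $\alpha$ we have
\begin{equation} \label{Eq}
 \int_0^\infty q\,d\beta\lesssim1 .
\end{equation}
Let $\Lambda(\beta)=\int_0^{2L}\mu\,d\alpha=\beta-\tau(2L,\beta)$. By Lemma~\ref{LAp}, $|\Lambda'|=|1-\nu(2L,\beta)|\lesssim u(2L,\beta)$. Fubini's theorem and \eqref{Eq} give
\[
 \int_0^\infty\frac{\Lambda}{\sigma^2}\,d\beta\lesssim1+\int_0^\infty\frac{u(2L,\beta)}\sigma\,d\beta\lesssim1 .
\]
As $u$ is non-decreasing in $\alpha$, \eqref{EAl} gives $b\lesssim u\Lambda/\sigma\le a\Lambda/\sigma$. Hence, by \eqref{EBe},
\[
 (r^{N/2}a)_\beta=\frac{N\nu}{2r}\,r^{N/2}(ua+cb)\lesssim\Big(q+\frac\Lambda{\sigma^2}\Big)r^{N/2}a .
\]
The factor in parentheses is integrable in $\beta$, which proves the bound for $a$.
It follows that $u,h\lesssim f\sigma^{-N/2}$ and $Y\lesssim f\sigma^{-1-N/2}$.

By \eqref{EXY}, the function $\tilde X=r^{N/2}X$ satisfies
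\[
 \tilde X_\beta=\tfrac12(N-1-\kappa d)\,\nu q\,\tilde X+\tfrac12r^{N/2-1}G_+\mu Y .
\]
The last term is non-negative. So \eqref{Eq} and Lemma~\ref{LDa} give
\[
 f'\lesssim\tilde X\lesssim f'+f\int_0^\beta\frac{\mu}{\sigma^2}\,d\beta' .
\]
In \eqref{EMu} the coefficient of $\mu$ is $O(Y+q)$, which is integrable in $\beta$. Therefore $\mu\approx1+\int_0^\beta X\,d\beta'$.

Fix $\alpha$ and put $m(\beta)=\max_{[0,\beta]}\tilde X(\alpha,\cdot)$. Then $\mu\lesssim1+wm$, and by \eqref{Ef}
\[
 m(\beta)\lesssim f'+\int_0^\beta\frac w{\sigma^2}\,m\,d\beta' .
\]
Since $w/\sigma^2$ is integrable, $m\lesssim f'$. Thus $\tilde X\approx f'$, and $\mu\approx1+f'\,(w-w(R))\approx1+f'w$.
\end{proof}

Since $u_\alpha\ge X>0$ for $\alpha>0$, parts (i) and (ii) of Theorem~\ref{TGl} are proved.

\subsection{Higher derivatives} \label{SSH}

Let $\theta=\log\sigma$, $\zeta=\sigma^{-N/2}$ and $\omega=w/\sigma$.
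Then $w_\theta=\sigma\zeta$, and $w_\theta/w$ equals $1/2$ or $1/\theta$.
The functions $\zeta$, $\omega$, $w_\theta/w$ are bounded with all their $\theta$-derivatives, and $\zeta$ and $\omega$ are integrable in $\theta$. Define
\[
 \Phi=(\hat r,\hat u,\hat h,\hat\nu,\hat Y)=\Big(\frac{r-\sigma}w,\frac u\zeta,\frac h\zeta,\frac{\nu-1}\zeta,\frac{\sigma Y}\zeta\Big),\qquad
 \Psi=(\hat X,\hat\mu)=\Big(\frac X\zeta,\frac\mu w\Big).
\]
They are bounded by Lemmas~\ref{LAp} and \ref{LDe}; for $\hat r$ use $|r_\alpha|\lesssim\mu\lesssim w$. Also $\Phi=0$ on $\alpha=0$.

\begin{lem} \label{LHi}
All derivatives $\partial_\alpha^j\partial_\theta^k(\Phi,\Psi)$ are bounded on $Q$.
\end{lem}

\begin{proof}
For $\alpha\le0$ this is clear from \eqref{ERe}. Let $\alpha\ge0$. We have
\[
 u=\zeta\hat u,\qquad c=1+\kappa\zeta\hat h,\qquad \nu=1+\zeta\hat\nu,\qquad \tilde r:=r/\sigma=1+\omega\hat r,
\]
and $c$, $\tilde r$ have positive lower bounds. By \eqref{EAl} and Lemma~\ref{LId},
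\begin{equation} \label{EPh}
\begin{gathered}
 \hat r_\alpha=(c-u)\hat\mu,\qquad
 \hat u_\alpha=\hat X+\omega c\hat\mu\hat u/\tilde r,\qquad
 \hat h_\alpha=\hat X+d\,\omega c\hat\mu\hat u/\tilde r,\\
 \hat\nu_\alpha=-\frac{1+\kappa}{2c}(\nu\hat X-\omega\hat\mu\hat Y)-(1+\kappa d)\,\omega\nu\hat\mu\hat u/\tilde r,\qquad
 2\tilde r\hat Y_\alpha=G_-\nu\hat X-\omega E_-\hat\mu\hat Y,
\end{gathered}
\end{equation}
and
\begin{align*}
 2\tilde r\hat X_\theta&=(N\tilde r-E_+\nu)\hat X+\omega G_+\hat\mu\hat Y,\\
 (w\hat\mu)_\theta&=\frac{1+\kappa}{2c}\big(w_\theta\nu\hat X-w\zeta\hat\mu\hat Y\big)+(1+\kappa d)\,w\zeta\nu\hat\mu\hat u/\tilde r .
\end{align*}
The polynomial $N\tilde r-E_+\nu$ vanishes when $\zeta=\omega=0$, and $\nu/c=1+\zeta(\hat\nu-\kappa\hat h)/c$. So the last two equations have the form
\begin{equation} \label{EPs}
 \hat X_\theta=\zeta H_1+\omega H_2,\qquad
 (w\hat\mu)_\theta=\tfrac{1+\kappa}2\,w_\theta\hat X+w\zeta H_3,
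\end{equation}
where the $H_i$ are polynomials in $\Phi,\Psi,\zeta,\omega,w_\theta/w,1/c$ and $1/\tilde r$.

We first take $k=0$ and argue by induction on $j$. If the $\alpha$-derivatives of order less than $j$ are bounded, then $\partial_\alpha^j\Phi$ is bounded by \eqref{EPh}.
Write $\Psi_j=(\hat X_j,\hat\mu_j)=\partial_\alpha^j\Psi$. By \eqref{EPs},
\[
 |\partial_\theta\hat X_j|\lesssim(\zeta+\omega)(1+|\Psi_j|),\qquad
 |\partial_\theta(w\hat\mu_j)|\lesssim w_\theta|\hat X_j|+w\zeta(1+|\Psi_j|).
\]
Integrate both inequalities from $\theta=\log R$, and divide the second by $w$, which is increasing. This gives
\[
 |\Psi_j|\lesssim1+\int_{\log R}^\theta(\zeta+\omega)(1+|\Psi_j|)\,d\theta' ,
\]
so $\Psi_j$ is bounded by Gronwall's inequality.

Now we argue by induction on $k$. Suppose the claim holds for all $j$ and fewer than $k$ derivatives in $\theta$.
Solving \eqref{EPs} for $\Psi_\theta$ and differentiating, we find that $\partial_\alpha^j\partial_\theta^k\Psi$ is bounded for all $j$.
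By \eqref{EPh}, $\partial_\theta^k\Phi$ solves a linear system in $\alpha\in[0,2L]$ with bounded coefficients, bounded source and zero data. So it is bounded. The same system then bounds its $\alpha$-derivatives one after another.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TGl}(iii)]
For a positive function $B$, write $g\prec B$ if
\[
 |\partial_\alpha^j\partial_\theta^kg|\lesssim w^\eta B\qquad\text{on }\alpha\ge0,\quad\text{for all }j,k\ge0\text{ and }\eta>0 .
\]
This relation is preserved when $g$ is differentiated, and $g_1\prec B_1$, $g_2\prec B_2$ imply $g_1g_2\prec B_1B_2$.

Let $g$ be one of $\hat\mu,\hat u,\hat h$. By Lemma~\ref{LDe}, $\hat\mu\approx f'+1/w$ and $\hat u,\hat h\lesssim f$.
By \eqref{Ef}, we therefore have $|g|\lesssim\hat\mu(\alpha,\theta)$ on the unit square $[\alpha-1,\alpha]\times[\theta,\theta+1]$.
On that square we apply the interpolation inequality
\[
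 \|g\|_{C^i}\lesssim\|g\|_{C^0}^{1-i/\ell}\,\|g\|_{C^\ell}^{i/\ell}
\]
with $\ell$ large, and we use Lemma~\ref{LHi}. It follows that each derivative of $g$ at $(\alpha,\theta)$ is $\lesssim\hat\mu^{1-\eta}$. Since $\hat\mu\gtrsim1/w$, this means $g\prec\hat\mu$.

Consequently $\mu\prec\mu$, and then $1/\mu\prec1/\mu$ by the chain rule. Also
\[
 (\chi h,\chi u)\prec\zeta\mu/w .
\]
By \eqref{EDr},
\[
 \partial_r=\frac1{2c\mu}\,\partial_\alpha+\frac1{2c\nu\sigma}\,\partial_\theta .
\]
Both coefficients are $\prec1/\mu$, because $1/c\prec1$, $1/\nu\prec1$ and $\mu\lesssim\sigma$.
Applying $\partial_r$ repeatedly, we obtain $\partial_r^j(\chi h,\chi u)\prec\zeta w^{-1}\mu^{1-j}$, which is (iii).
\end{proof}

\end{document}
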